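\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,dsfont}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\bbone}{\mathds{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\St}{\mathrm{St}}
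\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\sVec}{\mathrm{sVec}}
\newcommand{\lw}{{\textstyle\bigwedge}}
\newcommand{\uRep}{\underline{\mathrm{Rep}}}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}

\title{The Jacobi categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bF$ be a finite field and let $\chi$ be an even character of $\bF^{\times}$. From this data we construct a semi-simple pre-Tannakian category over $\bC$, which we call a \emph{Jacobi category}. It has superexponential growth, yet it has neither a discrete part nor a continuous part: it contains no non-trivial \'etale algebra, and its fundamental group has zero Lie algebra. We classify the simple objects and express their dimensions in terms of Jacobi sums. We show that the Jacobi categories govern the failure of Cartier's theorem for finite $\bF$-vector space schemes in tensor categories. We also recover the Delannoy category as a limit of Jacobi categories.
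\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{s:intro}

In characteristic zero, pre-Tannakian categories of moderate growth are representation categories of supergroups \cite{Deligne2}. Beyond moderate growth, two kinds of semi-simple examples have been studied. The first kind is continuous, and is typified by Deligne's categories $\uRep(\GL_t)$ and $\uRep(\mathbf{O}_t)$ \cite{Deligne3}. The second kind is discrete, and comes from oligomorphic groups \cite{HS1}. It includes $\uRep(\mathfrak{S}_t)$, Knop's $\uRep(\GL_t(\bF_q))$ \cite{Knop}, and the Delannoy category \cite{HSS}.

Harman and Snowden have proposed, as a working hypothesis, that every pre-Tannakian category in characteristic zero comes from a kind of group that mixes these two behaviors \cite[\S 1.1]{HS2}. Each behavior is detected by an intrinsic invariant. The continuous part is seen by the Lie algebra of Deligne's fundamental group \cite[\S 8]{Deligne1}. The discrete part is seen by the \'etale algebras in the category, from which one builds a group meant to play the role of the component group \cite[\S 1.4]{HS2}. In moderate growth, the only categories for which both invariants are trivial are $\Vect$ and $\sVec$. As far as we know, no other semi-simple category in the literature has been shown to escape both.

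The purpose of this paper is to show that there is a third kind of semi-simple category.

\begin{theorem} \label{thm:main}
For every finite field $\bF$ and every character $\chi \colon \bF^{\times} \to \bC^{\times}$ with $\chi(-1)=1$, there is a semi-simple pre-Tannakian category $\cJ(\bF,\chi)$ over $\bC$, of superexponential growth, such that:
\begin{enumerate}[(a)]
\item Every \'etale algebra in $\cJ(\bF,\chi)$ is a product of copies of the unit object.
\item The fundamental group of $\cJ(\bF,\chi)$ has zero Lie algebra.
\end{enumerate}
These categories fall into infinitely many equivalence classes.
\end{theorem}

In other words, there are non-trivial connected reductive groups with no Lie algebra. The working hypothesis is not a precise statement, so it cannot be formally refuted. However, the theorem rules out any version of it in which a semi-simple category is determined by an oligomorphic component group together with Lie-theoretic data. We will see that this is so even among categories that admit a fiber functor to an oligomorphic one.

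\subsection{The Jacobi categories}

Put $\cJ=\cJ(\bF,\chi)$. The category $\cJ$ is the additive--Karoubian envelope of a category with objects $X_0, X_1, \ldots$, where $X_n=X_1^{\otimes n}$. A morphism $X_m \to X_n$ is a linear combination of subspaces $R \subset \bF^m \oplus \bF^n$, each equipped with a volume element. Scaling the volume element by $c$ scales the morphism by $\chi(c)$. Transverse subspaces compose as linear relations, and non-transverse subspaces compose to zero. In particular, $\GL_n(\bF)$ acts on $X_n$, and the categorical trace of $g$ is $\chi(\det(1-g))$, where $\chi(0)=0$. The details are given in \S \ref{s:constr}.

\subsection{Main results}

We now describe our results more fully.

\textit{(a) Simple objects.} The category $\cJ$ is semi-simple. Its simple objects $L_{\rho}$ are indexed by the irreducible representations $\rho$ of the groups $\GL_n(\bF)$, for $n \ge 0$ (Theorem~\ref{thm:simple}). We determine the decomposition of $X_n$ and the dimension of each $L_{\rho}$ (\S \ref{ss:decomp}). For $n=1$ the dimensions are essentially Jacobi sums, whence the name.

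\textit{(b) \'Etale algebras.} All \'etale algebras in $\cJ$ are trivial (Theorem~\ref{thm:etale}). The reason is that $\cJ$ has a one-parameter group of tensor auto-equivalences, which acts non-trivially on every non-trivial tensor subcategory. This is incompatible with the rigidity of \'etale algebras.

\textit{(c) The Lie algebra.} The fundamental group of $\cJ$ has zero Lie algebra (Theorem~\ref{thm:lie}). Moreover, $\cJ$ does not embed in any category obtained by interpolating supergroups (Proposition~\ref{prop:interp}).

\textit{(d) Cartier's theorem.} Finite group schemes over $\bC$ are \'etale. In contrast, $\Spec(X_1)$ is a finite $\bF$-vector space scheme in $\cJ$ such that neither it nor its Cartier dual is \'etale. We prove a converse. Consider a finite $\bF$-vector space scheme with trivial object of integrals in any pre-Tannakian category over $\bC$. Then either it is \'etale, or its dual is \'etale, or it is the image of $\Spec(X_1)$ under a tensor functor from a Jacobi category (Theorem~\ref{thm:univ}).

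\textit{(e) Comparison with oligomorphic categories.} The category $\cJ(\bF,1)$ is a degeneration of the discrete category $\uRep(\GL_0(\bF))$ (\S \ref{ss:knop}). The category $\cJ(\bF_2,1)$ has a fiber functor to the oligomorphic category attached to the Cantor set (Proposition~\ref{prop:cantor}). For $\chi \ne 1$, the Delannoy category appears as a limit of $\cJ(\bF,\chi)$ as $\# \bF \to \infty$ (Proposition~\ref{prop:delannoy}).

\subsection{Connection to other work}

We have drawn on several sources.
\begin{itemize}
\item Tensor categories built from linear relations are due to Knop \cite{Knop}. Entova-Aizenbud and Heidersdorf \cite{EAH} gave a universal property for Knop's category, which concerns the \'etale case of (d).
\item Twisting a linearized category by a character of $\bF^{\times}$ is an idea of Snowden \cite{Snowden1}. His categories contain non-trivial \'etale algebras.
\item The action of linear relations on exterior algebras, in which non-transverse compositions vanish, is classical; see \cite{Neretin}.
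\item The constants $a$ and $b$ in \S \ref{s:univ} are modeled on the parameters of Tate--Oort \cite{TateOort} and Raynaud \cite{Raynaud}. From this point of view, $\Spec(X_1)$ is an analog of $\alpha_p$ in characteristic zero.
\item Kriz \cite{Kriz} has constructed a different $q$-analog of the Delannoy category, which is oligomorphic.
\item Coulembier, Etingof, and Ostrik \cite{CEO} conjecture that incompressible categories have moderate growth. We do not settle this: $\cJ$ is compressible (Remark~\ref{rmk:compress}).
\end{itemize}

\subsection{Outline}

The paper is organized as follows:
\begin{itemize}
\item In \S \ref{s:constr}, we construct $\cJ$.
\item In \S \ref{s:simple}, we prove semi-simplicity and study the simple objects.
\item In \S \ref{s:etale} and \S \ref{s:lie}, we complete the proof of Theorem~\ref{thm:main}.
\item In \S \ref{s:univ}, we establish the universal property.
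\item In \S \ref{s:compare}, we compare $\cJ$ with three oligomorphic categories.
\end{itemize}

\subsection{Notation}

A \defn{tensor category} is an additive $\bC$-linear symmetric monoidal category, and a \defn{tensor functor} is a $\bC$-linear symmetric monoidal functor. A tensor category is \defn{pre-Tannakian} if it is rigid and abelian, objects have finite length, Hom spaces are finite dimensional, and $\End(\bbone)=\bC$. The following notation is used throughout:
\begin{description}[align=right,labelwidth=2.5cm,leftmargin=!]
\item[$\bF$] a finite field with $q$ elements, of characteristic $p$
\item[$\chi$] a character of $\bF^{\times}$ with $\chi(-1)=1$, extended by $\chi(0)=0$
\item[$G_n$] the group $\GL_n(\bF)$
\item[$\gamma(f)$] the morphism in $\cJ$ attached to a linear map $f$ (see \S \ref{ss:comp})
\item[$Y_n$] the top summand of $X_n$ (see Theorem~\ref{thm:simple})
\item[$E$] the simple object attached to the trivial character of $G_1$
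\end{description}

\section{The construction} \label{s:constr}

In this section, we define $\cJ$ and show that it is a rigid tensor category.

\subsection{Pure elements}

Let $Z$ be a finite dimensional $\bF$-vector space. An element of the exterior algebra $\lw Z$ is \defn{pure} if it has the form $c \cdot z_1 \wedge \cdots \wedge z_r$ with $c \in \bF$, $z_i \in Z$, and $r \ge 0$. If it is non-zero, its \defn{support} is the span of the $z_i$. Every subspace is the support of a pure element, which is unique up to scaling. For a linear map $f$, we also write $f$ for the induced map on exterior algebras.

Let $\langle Z \rangle$ be the complex vector space spanned by symbols $[x]$, with $x \in \lw Z$ pure, modulo the relations $[cx]=\chi(c)[x]$ for $c \in \bF$. Choosing a pure element for each subspace of $Z$ gives a basis of $\langle Z \rangle$. Since $[-x]=[x]$, we never need to keep track of signs.

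A \defn{based space} is a vector space $V=\bF^n$ with its standard basis $e_1, \ldots, e_n$. We let
\[
\int_V \colon \lw(Z \oplus V) \to \lw Z
\]
be the linear map that extracts the coefficient of $e_1 \wedge \cdots \wedge e_n$. Suppose $z \in \lw(Z \oplus V)$ is non-zero and pure, with support $T$. We can write
\begin{equation} \label{eq:adapted}
z=z' \wedge (u_1+v_1) \wedge \cdots \wedge (u_t+v_t),
\end{equation}
where $z'$ is pure with support $T \cap Z$, the $u_j$ belong to $Z$, and the $v_j$ form a basis of $\pr_V(T)$. Thus $\int_V z$ vanishes if $t<n$, and equals $\det(v_1, \ldots, v_n) z'$ if $t=n$.

\subsection{Composition} \label{ss:comp}

Let $U$, $V$, and $W$ be based spaces. For pure elements $x \in \lw(U \oplus V)$ and $y \in \lw(V \oplus W)$, define
\begin{equation} \label{eq:comp}
y \circ x = \int_V d(x \wedge y) \in \lw(U \oplus W).
\end{equation}
Here $x \wedge y$ is formed in $\lw(U \oplus V \oplus V \oplus W)$, and $d(u,v,v',w)=(u,v-v',w)$. We say that subspaces $R \subset U \oplus V$ and $S \subset V \oplus W$ are \defn{transverse} if
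\[
(R \cap V) \cap (S \cap V)=0 \qquad \text{and} \qquad \pr_V(R)+\pr_V(S)=V.
\]

\begin{lemma} \label{lem:transverse}
Let $x$ and $y$ be non-zero, with supports $R$ and $S$. Then $y \circ x$ is pure, and it is non-zero if and only if $R$ and $S$ are transverse. In this case its support is the composite relation $S \circ R$, and $\dim(S \circ R)=\dim R+\dim S-\dim V$.
\end{lemma}

\begin{proof}
The first transversality condition says that $d$ is injective on $R \oplus S$, that is, $d(x \wedge y) \ne 0$. The second says that $d(R \oplus S)$ surjects onto $V$. The intersection of $d(R \oplus S)$ with $U \oplus W$ is $S \circ R$. Now apply \eqref{eq:adapted}.
\end{proof}

\begin{definition}
The category $\cJ^0$ has an object $X_V$ for each based space $V$. We put $\Hom(X_U,X_V)=\langle U \oplus V \rangle$ and $[y] \circ [x]=[y \circ x]$. We write $X_n$ for $X_{\bF^n}$ and $X$ for $X_1$. The \defn{Jacobi category} $\cJ=\cJ(\bF,\chi)$ is the additive--Karoubian envelope of $\cJ^0$.
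\end{definition}

Composition is associative. Indeed, up to sign, both bracketings of $z \circ y \circ x$ are obtained from $x \wedge y \wedge z$ by taking differences in the two intermediate spaces and then integrating over both of them.

For a linear map $f \colon V \to W$, let $\gamma(f) \colon X_V \to X_W$ be the class of $\bigwedge_i (e_i+fe_i)$. Its support is the graph of $f$.

\begin{lemma} \label{lem:gamma}
Let $x \in \lw(U \oplus V)$ be pure. For $g \colon V \to W$ linear and $h \in \GL(U)$, we have
\[
\gamma(g) \circ [x]=[(1 \oplus g)x], \qquad [x] \circ \gamma(h)=\chi(\det h) \cdot [(h^{-1} \oplus 1)x].
\]
\end{lemma}

\begin{proof}
It suffices to treat $x=\bigwedge_j (u_j+v_j)$. For the first formula, the integrand in \eqref{eq:comp} is
\[
\lw_j (u_j+v_j) \wedge \lw_i (-e_i+ge_i) = \lw_j (u_j+gv_j) \wedge \lw_i(-e_i+ge_i),
\]
and its integral over $V$ is $\pm \bigwedge_j (u_j+gv_j)$. The second formula follows in the same way, after writing $\bigwedge_i(e_i+he_i)=\det(h) \bigwedge_i (h^{-1}e_i+e_i)$.
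\end{proof}

It follows that $\gamma(1)$ is an identity morphism and that $\gamma(g)\gamma(f)=\gamma(gf)$. In particular, $G_n$ acts on $X_n$.

\subsection{The tensor structure} \label{ss:tensor}

We put $X_V \otimes X_{V'}=X_{V \oplus V'}$ and $[x] \otimes [x']=[x \wedge x']$. This is compatible with composition since $\int_{V \oplus V'}=\pm \int_V \int_{V'}$. The symmetry is obtained by applying $\gamma$ to the map exchanging $V$ and $V'$; it is natural by Lemma~\ref{lem:gamma}. Thus $\cJ$ is a tensor category with unit $\bbone=X_0$, and $\End(\bbone)=\bC$. Moreover, $\gamma$ is a symmetric monoidal functor from based spaces, under $\oplus$, to $\cJ$.

The element $\kappa \in \lw(V \oplus V)$ that defines $\gamma(1)$ also defines morphisms $\bbone \to X_V \otimes X_V$ and $X_V \otimes X_V \to \bbone$. The calculation in Lemma~\ref{lem:gamma} shows that contracting a summand $V$ of any pure element against $\kappa$ just renames that summand, up to sign. Hence these two morphisms make $X_V$ self-dual, and $\cJ$ is rigid. Furthermore, the adjunction
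\begin{equation} \label{eq:bend}
\Hom(X_U \otimes X_V, X_W) = \Hom(X_U, X_V \otimes X_W)
\end{equation}
is the identity map of $\langle U \oplus V \oplus W \rangle$. For pure $x,y \in \lw V$, regarded as morphisms $\bbone \to X_V$ and $X_V \to \bbone$, we have
\begin{equation} \label{eq:pairing}
[y] \circ [x]=\chi \big( {\textstyle \int_V} x \wedge y \big).
\end{equation}
Applying this to $(g \oplus 1)\kappa$ and $\kappa$, we find that for any endomorphism $g$ of $V$,
\begin{equation} \label{eq:trace}
\tr \gamma(g)=\chi(\det(1-g)).
\end{equation}
In particular, $\dim X=0$.

\subsection{The grading} \label{ss:grading}

If $x \in \lw(U \oplus V)$ has support $R$, we define the \defn{degree} of the morphism $[x] \colon X_U \to X_V$ to be $\dim R-\dim U$. This gives a $\bZ$-grading on each Hom space of $\cJ^0$. Degree is additive under tensor products, and also under composition by Lemma~\ref{lem:transverse}. Each $\gamma(f)$ has degree zero.

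\section{Simple objects} \label{s:simple}

In this section, we show that $\cJ$ is semi-simple and classify its simple objects. We then decompose $X_n$ and compute dimensions.

\subsection{Classification of simples}

Let $\cJ_{<n}$ be the full subcategory of $\cJ$ consisting of summands of direct sums of the $X_r$ with $r<n$. The main theorem of this section is the following.

\begin{theorem} \label{thm:simple}
We have the following:
\begin{enumerate}[(a)]
\item The category $\cJ$ is semi-simple and pre-Tannakian.
\item There is a decomposition $X_n=Y_n \oplus Y'_n$, where $Y'_n$ belongs to $\cJ_{<n}$ and $Y_n$ has no non-zero morphisms to or from $\cJ_{<n}$. The map $\gamma \colon \bC[G_n] \to \End(Y_n)$ is an isomorphism.
\item Write $Y_n=\bigoplus_{\rho} \rho \otimes L_{\rho}$, where $\rho$ runs over the irreducible representations of $G_n$. As $n$ and $\rho$ vary, the $L_{\rho}$ form a complete irredundant list of simple objects.
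\end{enumerate}
\end{theorem}

Since $\dim \End(X_n) \ge q^{n^2}$, the theorem shows that $\cJ$ has superexponential growth. The proof uses two lemmas.

\begin{lemma} \label{lem:perfect}
For all objects $A$ and $B$ of $\cJ$, the trace pairing $\Hom(A,B) \times \Hom(B,A) \to \bC$ is perfect.
\end{lemma}

\begin{proof}
The statement passes to direct sums and summands. By rigidity, it therefore suffices to show that the pairing \eqref{eq:pairing} on $\langle V \rangle$ is perfect, for $V=\bF^n$. The numbers of subspaces of dimensions $r$ and $n-r$ are equal. So it suffices to show that a combination of $r$-dimensional subspaces vanishes if it pairs to zero with all $(n-r)$-dimensional subspaces.

Put $x_0=e_1 \wedge \cdots \wedge e_r$ and $y_0=e_{r+1} \wedge \cdots \wedge e_n$. The stabilizers of their supports in $G=G_n$ are opposite parabolic subgroups $MN$ and $MN^-$, where $M=G_r \times G_{n-r}$. Let $e_N$ and $e_{N^-}$ be the averaging idempotents of the unipotent radicals. We use the theorem of Howlett and Lehrer \cite[Theorem~2.4]{HL} that right multiplication by $e_{N^-}$ is an isomorphism $\bC[G]e_N \to \bC[G]e_{N^-}$.

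Let $\psi$ be the character $(g_1,g_2) \mapsto \chi(\det g_1)$ of $M$, and let $e_{\psi} \in \bC[M]$ be its idempotent. The map $[gx_0] \mapsto ge_Ne_{\psi}$ identifies the span of the $r$-dimensional subspaces with $\bC[G]e_Ne_{\psi}$. Put $\varphi(g)=\chi(\int_V gx_0 \wedge y_0)$, which is $\chi$ of the upper left $r \times r$ minor of $g$. This function vanishes off $N^-MN$, and $\varphi(n^-mn)=\psi(m)$. It follows that the coefficient of $h \in G$ in $ge_Ne_{\psi}e_{N^-}$ is $\varphi(h^{-1}g)$, up to a non-zero constant independent of $g$ and $h$. On the other hand,
\[
[hy_0] \circ [gx_0]=\chi(\det h) \varphi(h^{-1}g).
\]
Thus an element of $\bC[G]e_Ne_{\psi}$ that pairs to zero with every $[hy_0]$ is killed by $e_{N^-}$, and so vanishes.
\end{proof}

The \defn{rank} of a subspace $R \subset U \oplus V$ is the common dimension of the isomorphic spaces $\pr_U(R)/(R \cap U)$ and $\pr_V(R)/(R \cap V)$.

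\begin{lemma} \label{lem:rank}
The morphisms $X_U \to X_V$ that factor through $\cJ_{<n}$ form the span of the subspaces of rank less than $n$.
\end{lemma}

\begin{proof}
Let $R \subset U \oplus V'$ and $S \subset V' \oplus V$. Then $\pr_V(S \circ R) \subset \pr_V(S)$ and $(S \circ R) \cap V \supset S \cap V$. So the rank of $S \circ R$ is at most that of $S$, which is at most $\dim V'$.

Conversely, let $T \subset U \oplus V$ be given. Put $I=\pr_V(T)$ and $V'=I/(T \cap V)$, and choose a basis of $V'$. Let $R$ be the image of $T$ in $U \oplus V'$, and let $S=\{(\bar{v},v) \mid v \in I\} \subset V' \oplus V$. Then $R \cap V'=0$ and $\pr_{V'}(S)=V'$, so $R$ and $S$ are transverse. Since $S \circ R=T$, the morphism attached to $T$ factors through $X_{V'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
We proceed by induction on $n$. Suppose that every object of $\cJ_{<n}$ is a direct sum of objects from a finite list $\{L\}$, with $\End(L)=\bC$ and with no non-zero morphisms between distinct members. Lemma~\ref{lem:perfect} shows that $\dim L \ne 0$ for each $L$. The composition pairing
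\[
\Hom(X_n,L) \times \Hom(L,X_n) \to \End(L)=\bC
\]
is the trace pairing divided by $\dim L$, and so it is perfect. Choose dual bases $r_{L,j}$ and $i_{L,j}$. Then $\sum_{L,j} i_{L,j}r_{L,j}$ is an idempotent of $\End(X_n)$. Its image $Y'_n$ belongs to $\cJ_{<n}$, and its complement $Y_n$ has no non-zero morphisms to or from any $L$.

Thus $\End(Y_n)$ is the quotient of $\End(X_n)$ by the morphisms factoring through $\cJ_{<n}$. The subspaces of $\bF^n \oplus \bF^n$ of rank $n$ are the graphs of elements of $G_n$, so this quotient is $\bC[G_n]$ by Lemma~\ref{lem:rank}. This is a semi-simple algebra. Adjoining the resulting objects $L_{\rho}$ to the list therefore completes the inductive step. It follows that $\cJ$ is a semi-simple abelian category with simple objects $L_{\rho}$.
\end{proof}

Let $\pi_n \in \End(X_n)$ be the projector onto $Y_n$. The element $1-\pi_n$ is the identity of the ideal $\End(Y'_n)$, which is homogeneous by Lemma~\ref{lem:rank}. Thus $\pi_n$ has degree zero. For each $\rho$ we fix a primitive idempotent $e_{\rho} \in \bC[G_n]$ with $\bC[G_n]e_{\rho} \cong \rho$, and we realize $L_{\rho}$ as the image of the degree zero idempotent $\pi_n \gamma(e_{\rho})$. In this way, all Hom spaces between direct sums of tensor products of the $L_{\rho}$ become graded, compatibly with composition and tensor product.

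\subsection{Morphisms between top summands}

Suppose that the source and target of a Hom space are written as tensor products of objects $X_V$. We refer to the spaces $V$ that occur as \defn{slots}. A subspace $R$ of the direct sum of all slots is \defn{degenerate at the slot $V$} if $R \cap V \ne 0$ or $\pr_V(R) \ne V$.

\begin{proposition} \label{prop:slots}
Choose some of the slots, and replace the corresponding factors $X_V$ by their top summands. The resulting Hom space is the quotient of the original one by the span of the subspaces that are degenerate at one or more of the chosen slots. In particular, it has a basis indexed by the remaining subspaces.
\end{proposition}

\begin{proof}
Composing with $\pi_{\dim V}$ at the slot $V$ defines an idempotent operator on the Hom space. These operators commute for different slots. It is thus enough to show that the kernel of a single one is spanned by the subspaces degenerate at $V$. The category $\cJ_{<n}$ is stable under duality, so $\pi_n$ is its own transpose. Using \eqref{eq:bend}, we may therefore assume that $V$ is the whole target. The kernel then consists of the morphisms factoring through $\cJ_{<\dim V}$, and degenerate means rank less than $\dim V$. Now apply Lemma~\ref{lem:rank}.
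\end{proof}

\subsection{Decomposition and dimensions} \label{ss:decomp}

We write $\times$ for parabolic induction, $\chi_a$ for the character $\chi \circ \det$ of $G_a$, and $1_b$ for the trivial character of $G_b$.

\begin{proposition} \label{prop:decomp}
Let $\rho$ be an irreducible representation of $G_r$. As representations of $G_n$, we have
\[
\Hom(L_{\rho},X_n) \cong \bigoplus_{a+r+b=n} \chi_a \times \rho \times 1_b.
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:slots}, $\Hom(Y_r,X_n)$ has a basis indexed by subspaces $R \subset \bF^r \oplus \bF^n$ that are non-degenerate at $\bF^r$. Such a subspace amounts to a flag $K \subset I \subset \bF^n$ together with an isomorphism $w \colon \bF^r \to I/K$. It is the support of $x \wedge \bigwedge_i (e_i+we_i)$, where $x$ is a pure element with support $K$. By Lemma~\ref{lem:gamma}, $G_n$ acts on the pair $(x,w)$ in the natural way, and $G_r$ acts by precomposition on $w$. Hence
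\[
\Hom(Y_r,X_n) \cong \bigoplus_{a+r+b=n} \chi_a \times \bC[G_r] \times 1_b
\]
as a bimodule. Now multiply on the right by $e_{\rho}$.
\end{proof}

Let $J_n$ be the class function $g \mapsto \chi(\det(1-g))$ on $G_n$, and let $\St_n$ be the Steinberg character.

\begin{corollary} \label{cor:dim}
We have the following identity of class functions on $G_n$:
\[
\sum_{\rho} \dim(L_{\rho}) \cdot \rho = \sum_{a+r+b=n} (-1)^{a+b} (\chi_a \St_a) \times J_r \times \St_b.
\]
In particular, for a character $\psi$ of $G_1$,
\[
\dim L_{\psi} = \frac{1}{q-1} \sum_{c \in \bF^{\times}} \psi^{-1}(c) \chi(1-c) - \delta_{\psi,1}-\delta_{\psi,\chi}.
\]
\end{corollary}

\begin{proof}
We work in the ring of formal sums of class functions on the groups $G_n$, under $\times$. By \eqref{eq:trace} and Proposition~\ref{prop:decomp},
\[
\sum_n J_n=\Big(\sum_a \chi_a \Big) \times \Big(\sum_{\rho} \dim(L_{\rho}) \rho \Big) \times \Big(\sum_b 1_b \Big).
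\]
The usual expression for $\St_b$ as an alternating sum over parabolic subgroups says that the inverse of $\sum 1_b$ is $\sum (-1)^b \St_b$. Twisting by $\chi \circ \det$ gives the inverse of $\sum \chi_a$.
\end{proof}

\section{\'Etale algebras} \label{s:etale}

In this section, we show that $\cJ$ has no discrete part.

\subsection{The main theorem}

Following \cite{HS2}, a commutative unital algebra $A$ in a rigid tensor category is \defn{\'etale} if its trace pairing $A \otimes A \to \bbone$ is perfect. Tensor products of \'etale algebras are \'etale.

\begin{theorem} \label{thm:etale}
Every \'etale algebra in $\cJ$ is a product of copies of $\bbone$.
\end{theorem}

The proof has two halves. We first show that the grading of \S \ref{ss:grading} is essential on the tensor subcategory generated by any non-trivial simple object. We then show that it is inessential on the tensor powers of an \'etale algebra.

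\subsection{The object $E$}

Let $\theta=(q-1)^{-1} \sum_{c \in \bF^{\times}} \gamma(c)$, which is an idempotent of $\End(X)$. Let $E$ be the simple object cut out by $\pi_1 \theta$.

\begin{lemma} \label{lem:E1}
If $L \ne \bbone$ is simple, then $E$ is a summand of $L \otimes L^{\vee}$.
\end{lemma}

\begin{proof}
Write $L=L_{\rho}$, where $\rho$ is a representation of $G_n$ with $n \ge 1$, and put $V=\bF^n$. For $g \in G_n$ and $w \in V \setminus \{0\}$, define $f_{g,w} \colon \bF \oplus V \to V$ by $f_{g,w}(c,v)=cw+gv$. The graphs of these maps are distinct, and they are non-degenerate at all three slots. Put $\mu=\sum_{w \ne 0} \gamma(f_{1,w})$. For $c \in \bF^{\times}$ and $g \in G_n$, we have
\[
\mu \circ (\gamma(c) \otimes 1)=\mu, \qquad
\gamma(g) \circ \mu=\sum_{w \ne 0} \gamma(f_{g,w})=\mu \circ (1 \otimes \gamma(g)).
\]
Let $\bar{\mu} \colon Y_1 \otimes Y_n \to Y_n$ be the morphism induced by $\mu$. By Proposition~\ref{prop:slots}, the morphisms $\gamma(g)\bar{\mu}$ are linearly independent. Thus $\gamma(e_{\rho})\bar{\mu}$ is non-zero. It equals $\gamma(e_{\rho}) \bar{\mu} (\theta \otimes \gamma(e_{\rho}))$, and so defines a non-zero morphism $E \otimes L \to L$.
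\end{proof}

\begin{lemma} \label{lem:E2}
The space $\Hom(E^{\otimes q},E)$ contains non-zero elements of degrees $0$ and $1-q$.
\end{lemma}

\begin{proof}
The space in question consists of the invariants of $T=(\bF^{\times})^q \times \bF^{\times}$ in $\Hom(Y_1^{\otimes q},Y_1)$. By Proposition~\ref{prop:slots}, the latter has a basis indexed by the subspaces of $\bF^q \oplus \bF$ that are non-degenerate at all $q+1$ slots. The group $T$ permutes the lines spanned by the basis vectors.

Two such subspaces are the graph of $(v_i) \mapsto \sum v_i$ and the line spanned by $(1, \ldots, 1)$. They have degrees $0$ and $1-q$. The stabilizer of each one in $T$ is the diagonal copy of $\bF^{\times}$. By Lemma~\ref{lem:gamma}, a diagonal element $c$ acts on a morphism of degree $d$ by $\chi(c)^d$. This is trivial for $d=0$ and for $d=1-q$. Hence both basis vectors have non-zero average over $T$.
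\end{proof}

\subsection{Rigidity of \'etale algebras}

Let $A$ be an \'etale algebra in $\cJ$, with multiplication $m$. We identify the object $A$ with a direct sum of $L_{\rho}$'s, so that the spaces $\Hom(A^{\otimes r},A^{\otimes s})$ are graded. Let $\partial$ be the operator that multiplies a homogeneous morphism by its degree. It satisfies the Leibniz rule for both composition and tensor product, and it kills the symmetry. For $D \in \End(A)$, let $D^{(r)} \in \End(A^{\otimes r})$ be the sum of $r$ copies of $D$, one acting on each factor.

\begin{lemma} \label{lem:inner}
There exists $D \in \End(A)$ such that $\partial f=f D^{(r)}-D^{(s)} f$ for every morphism $f \colon A^{\otimes r} \to A^{\otimes s}$.
\end{lemma}

\begin{proof}
We describe morphisms using elements, as in \cite[\S 2]{HS2}. Let $\delta=\sum x_i \otimes y_i \colon \bbone \to A \otimes A$ be the co-evaluation for the trace pairing. It satisfies $\sum ux_i \otimes y_i=\sum x_i \otimes y_iu$. The trace of multiplication by $u$ is the trace pairing of $u$ with $\sum x_iy_i$, and so $\sum x_iy_i=1$.

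Put $c=\partial m$. Applying $\partial$ to the associative law gives
\[
t \cdot c(u,v)-c(tu,v)+c(t,uv)-c(t,u) \cdot v=0.
\]
Define $D(v)=\sum x_i c(y_i,v)$. Taking $t=y_i$, multiplying by $x_i$, and summing, we obtain
\[
c(u,v)=uD(v)+D(u)v-D(uv).
\]
Now put $\partial' f=\partial f-fD^{(r)}+D^{(s)}f$. The operator $\partial'$ also satisfies both Leibniz rules and kills the symmetry, and we have just shown that $\partial' m=0$. It follows that $\partial'$ is a derivation of the commutative algebra $\Gamma_s=\Hom(\bbone,A^{\otimes s})$ for every $s$.

This algebra is reduced. Indeed, nilpotent endomorphisms in $\cJ$ have trace zero, so a nilpotent element of $\Gamma_s$ is orthogonal to $\Gamma_s$ under the trace pairing of $A^{\otimes s}$. But this pairing is perfect on $\Gamma_s$, since $A^{\otimes s}$ is \'etale and $\cJ$ is semi-simple. Thus $\Gamma_s$ is a finite product of copies of $\bC$, and so $\partial'$ vanishes on it.

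Finally, let $f \colon A^{\otimes r} \to A^{\otimes s}$ be arbitrary, and let $\delta_r \in \Gamma_{2r}$ be the co-evaluation for $A^{\otimes r}$. Both $\delta_r$ and $(f \otimes 1)\delta_r$ are killed by $\partial'$. Therefore $(\partial' f \otimes 1)\delta_r=0$, and so $\partial' f=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:etale}]
Let $A$ and $D$ be as above. The algebra $\End(A)$ is concentrated in degree zero, so Lemma~\ref{lem:inner} shows that $D$ is central in it. Thus $D$ acts by a scalar on each simple summand of $A$.

Suppose that one of these summands, say $L$, is not $\bbone$. Since $A$ is self-dual, it also has a summand $L' \cong L^{\vee}$. Let $d$ and $d'$ be the scalars by which $D$ acts on $L$ and $L'$. By Lemma~\ref{lem:E1}, there is a non-zero homogeneous morphism $i \colon E \to L \otimes L'$. It has a retraction $j$, which we may take to be homogeneous. For any non-zero homogeneous $\mu \colon E^{\otimes q} \to E$, the morphism
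\[
f=i \circ \mu \circ j^{\otimes q} \colon (L \otimes L')^{\otimes q} \to L \otimes L'
\]
is non-zero and homogeneous. Regard it as a morphism $A^{\otimes 2q} \to A^{\otimes 2}$. Lemma~\ref{lem:inner} gives $\partial f=(q-1)(d+d')f$. Hence the degree of $\mu$ is independent of $\mu$, which contradicts Lemma~\ref{lem:E2}.

Thus $A$ is a direct sum of copies of $\bbone$. It is therefore an ordinary \'etale $\bC$-algebra, and the theorem follows.
\end{proof}

\subsection{Further consequences}

For $u \in \bC^{\times}$, multiplying morphisms of degree $d$ by $u^d$ defines a tensor auto-equivalence $\varphi_u$ of $\cJ$.

\begin{corollary}
If $\varphi_u$ is isomorphic to the identity as a tensor functor, then $u^{q-1}=1$.
\end{corollary}

\begin{proof}
Such an isomorphism acts on $E$ by a scalar, so $\varphi_u$ acts on $\Hom(E^{\otimes q},E)$ by a scalar. Now apply Lemma~\ref{lem:E2}.
\end{proof}

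\begin{corollary} \label{cor:infinite}
The Jacobi categories fall into infinitely many equivalence classes.
\end{corollary}

\begin{proof}
Let $\nu$ be the minimum of $\dim \End((L \otimes L^{\vee})^{\otimes 2})$ over simple objects $L \ne \bbone$. This is an invariant of the tensor category, and $\nu \ge \dim \End(E \otimes E)$ by Lemma~\ref{lem:E1}. Modulo morphisms factoring through $\cJ_{<2}$, the idempotent defining $E \otimes E$ is the averaging idempotent of the diagonal torus $T \subset G_2$. Thus $\nu \ge \#(T \backslash G_2/T)$. The function $g_{11}g_{22}/g_{12}g_{21}$ shows that there are at least $q-2$ double cosets. So $\nu$ is unbounded as $q$ grows.
\end{proof}

\section{The Lie algebra} \label{s:lie}

In this section, we show that $\cJ$ has no continuous part, and that it is not an interpolation.

\subsection{Infinitesimal symmetries}

Let $\pi$ be the fundamental group of $\cJ$ \cite[\S 8]{Deligne1}. Its coordinate ring $\cO(\pi)$ is the co-end of $Z^{\vee} \otimes Z$ over the objects $Z$ of $\cJ$. Let $I$ be the augmentation ideal. The Lie algebra of $\pi$ is the dual of $I/I^2$.

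For an object $W$, a morphism $W \otimes \cO(\pi) \to \bbone$ is the same as a natural family of morphisms $d_Z \colon W \otimes Z \to Z$. It is a derivation at the identity exactly when
\begin{equation} \label{eq:leibniz}
d_{Z \otimes Z'}=d_Z \otimes 1+1 \otimes d_{Z'},
\end{equation}
where the symmetry is left implicit. Since $\cJ$ is semi-simple, $I/I^2$ vanishes if and only if every such family is zero.

\begin{theorem} \label{thm:lie}
The Lie algebra of $\pi$ is zero.
\end{theorem}

\begin{proof}
Let $d$ satisfy \eqref{eq:leibniz}. Let $\Delta_n \colon X \to X^{\otimes n}$ and $m_n \colon X^{\otimes n} \to X$ be obtained by applying $\gamma$ to the diagonal map and the sum map. Then $m_n\Delta_n=\gamma(n)$. Take $n=p+1$, so that $m_n\Delta_n=\id$. By naturality,
\[
d_X=m_n \circ d_{X^{\otimes n}} \circ (1_W \otimes \Delta_n).
\]
Expanding by \eqref{eq:leibniz} gives $n$ terms, which are all equal since $m_n$ and $\Delta_n$ are symmetric. The first term is
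\[
m_2 \circ (d_X \otimes m_p\Delta_p) \circ (1_W \otimes \Delta_2).
\]
Now $m_p\Delta_p=\gamma(0)=m_0\Delta_0$. Since $(1 \otimes \Delta_0)\Delta_2$ and $m_2(1 \otimes m_0)$ are both the identity, this term is $d_X$. Thus $d_X=(p+1)d_X$, and so $d_X=0$. It follows that $d$ vanishes on all tensor powers of $X$, and hence on all objects.
\end{proof}

Theorem~\ref{thm:main} now follows from Theorems~\ref{thm:simple}, \ref{thm:etale}, and~\ref{thm:lie}, together with Corollary~\ref{cor:infinite}.

\subsection{Interpolation}

The morphisms $m_2$, $\Delta_2$, $m_0$, $\Delta_0$, and $\gamma(-1)$ make $X$ into a commutative and co-commutative Hopf algebra. The group scheme $\Spec(X)$ is killed by $p$.

\begin{proposition} \label{prop:interp}
Let $(K_i)$ be a family of fields, and fix an embedding of $\bC$ into an ultraproduct of the $K_i$. There is no tensor functor from $\cJ$ to the corresponding ultraproduct of the categories of finite dimensional super vector spaces over $K_i$.
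\end{proposition}

\begin{proof}
Suppose there is one, and let $(H_i)$ be the image of $X$. For almost all $i$, the characteristic of $K_i$ is neither $2$ nor $p$, the super-dimension of $H_i$ is zero in $K_i$, and $\Spec(H_i)$ is a finite commutative supergroup scheme killed by $p$. Its cotangent space at the identity is killed by $p$, and so vanishes. Thus $\Spec(H_i)$ is an ordinary \'etale group scheme, whose order is a power of $p$. This order is non-zero in $K_i$, a contradiction.
\end{proof}

\section{The universal property} \label{s:univ}

In this section, we show that the Jacobi categories account for the finite $\bF$-vector space schemes that violate Cartier's theorem. Fix a pre-Tannakian category $\cC$ over $\bC$.

\subsection{Statement}

An \defn{$\bF$-Hopf algebra} in $\cC$ is a symmetric monoidal functor $H$ from based spaces and linear maps, under $\oplus$, to $\cC$. We also write $H$ for $H(\bF)$. This object is a commutative and co-commutative Hopf algebra, with structure maps $m$, $\eta$, $\Delta$, $\epsilon$, and $\Spec(H)$ is a finite $\bF$-vector space scheme. For $\bF=\bF_p$, this just means a finite commutative group scheme killed by $p$.

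An \defn{orientation} of $H$ is a pair of morphisms $\iota \colon \bbone \to H$ and $\tau \colon H \to \bbone$ such that
\[
m \circ (\iota \otimes 1)=\iota \epsilon, \qquad (1 \otimes \tau) \circ \Delta=\eta\tau, \qquad \tau\iota=1.
\]
The first two conditions say that $\iota$ and $\tau$ are \defn{integrals}. Every Hopf algebra in $\cC$ has a pair of integrals of this kind with $\bbone$ replaced by an invertible object \cite{BKLT}, so an orientation exists when that object is trivial. We put
\[
a=\epsilon\iota \in \bC, \qquad b=\tau\eta \in \bC.
\]

For example, $\gamma$ is an $\bF$-Hopf algebra in $\cJ$ with underlying object $X$. It is oriented by $\iota=[e_1] \in \Hom(\bbone,X)$ and $\tau=[1] \in \Hom(X,\bbone)$. Here $a=b=0$ by \eqref{eq:pairing}, and $\gamma(c)\iota=\chi(c)\iota$.

\begin{theorem} \label{thm:univ}
Let $H$ be an oriented $\bF$-Hopf algebra in $\cC$.
\begin{enumerate}[(a)]
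\item There is an even character $\chi$ of $\bF^{\times}$ such that $H(c)\iota=\chi(c)\iota$ for all $c \in \bF^{\times}$.
\item The algebra $H$ is \'etale if and only if $a \ne 0$, and the algebra $H^{\vee}$ is \'etale if and only if $b \ne 0$.
\item If neither is \'etale, there is a tensor functor $\cJ(\bF,\chi) \to \cC$ carrying the oriented $\bF$-Hopf algebra $X$ to $H$. It is unique up to isomorphism.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:univ}}

For a based space $V$, let $\iota_V$ and $\tau_V$ be the corresponding tensor powers of $\iota$ and $\tau$. A \defn{shear} of $U \oplus V$ is a map $s(u,v)=(u+f(v),v)$, with $f \colon V \to U$ linear. The morphism $H(s)$ co-multiplies in $H(V)$, applies $H(f)$ to one factor, and multiplies the result into $H(U)$. The two integral conditions therefore give
\begin{equation} \label{eq:shear}
H(s) \circ (\iota_U \otimes 1)=\iota_U \otimes 1, \qquad (1 \otimes \tau_V) \circ H(s)=1 \otimes \tau_V.
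\end{equation}

\begin{lemma} \label{lem:univ-1}
There is an even character $\chi$ such that $H(g)\iota_V=\chi(\det g)\iota_V$ and $\tau_V H(g)=\chi(\det g) \tau_V$ for all $g \in \GL(V)$.
\end{lemma}

\begin{proof}
Let $\iota' \colon \bbone \to H$ be any integral. By \eqref{eq:shear}, $\iota' \otimes \iota$ is fixed by both upper and lower unipotent matrices, and thus by $\SL_2(\bF)$. In particular, it is fixed by $(x,y) \mapsto (y,-x)$, so $\iota' \otimes \iota=\iota \otimes H(-1)\iota'$. Applying $1 \otimes \tau$ gives $\iota'=(\tau H(-1)\iota') \cdot \iota$.

Taking $\iota'=H(c)\iota$, we see that $H(c)\iota=\chi(c)\iota$ for a character $\chi$. Taking $\iota'=\iota$, we see that $\chi(-1)=1$. The dual argument shows that $\tau H(c)$ is a multiple of $\tau$, and evaluating on $\iota$ shows that the multiple is $\chi(c)$. The lemma follows, since $\GL(V)$ is generated by shears and diagonal matrices.
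\end{proof}

Let $\beta_V \colon H(V) \otimes H(V) \to \bbone$ be the composite of $\tau_V$ with $H((v,v') \mapsto v-v')$. Let $\kappa_V \colon \bbone \to H(V) \otimes H(V)$ be the composite of $H(v \mapsto (v,v))$ with $\iota_V$. Both are symmetric.

\begin{lemma} \label{lem:univ-2}
We have $(\beta_V \otimes 1)(1 \otimes \kappa_V)=\id$. Thus $\beta_V$ and $\kappa_V$ make $H(V)$ self-dual.
\end{lemma}

\begin{proof}
The left side is $(\tau_V \otimes 1) H(\phi) (1 \otimes \iota_V)$, where $\phi(x,t)=(x-t,t)$. We have $\phi=\phi_2 \sigma \phi_1$, where $\phi_1(x,t)=(x,x-t)$, the map $\sigma$ exchanges the two factors, and $\phi_2(y,x)=(y,x-y)$. By \eqref{eq:shear} and Lemma~\ref{lem:univ-1}, $H(\phi_1)$ fixes $1 \otimes \iota_V$ and $H(\phi_2)$ fixes $\tau_V \otimes 1$. What remains is $\tau_V\iota_V \cdot \id=\id$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
(a) This is contained in Lemma~\ref{lem:univ-1}.

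(b) By Lemma~\ref{lem:univ-2}, the pairing $\tau m$ is perfect, with co-evaluation $(1 \otimes H(-1))\Delta\iota$. Applying $m$ to this co-evaluation gives $H(0)\iota=a\eta$. Thus the trace pairing of $H$ is $a \cdot \tau m$, which is perfect exactly when $a \ne 0$. The statement for $H^{\vee}$ is dual.

(c) Suppose $a=b=0$, and let $Z$ be a based space. For vectors $z_1, \ldots, z_r \in Z$, regarded as a linear map $z \colon \bF^r \to Z$, consider $H(z) \circ \iota^{\otimes r} \colon \bbone \to H(Z)$. By Lemma~\ref{lem:univ-1}, replacing $z$ by $zg$ with $g \in G_r$ multiplies this morphism by $\chi(\det g)$. If $z$ is not injective, we can use this to arrange that $z_r=0$, and then the morphism vanishes since $a=0$. We thus obtain a linear map
\[
\Psi \colon \langle Z \rangle \to \Hom(\bbone,H(Z)), \qquad [z_1 \wedge \cdots \wedge z_r] \mapsto H(z) \circ \iota^{\otimes r}.
\]
It carries wedge products to tensor products, and $H(f)\Psi[x]=\Psi[fx]$ for linear maps $f$.

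We claim that $(1 \otimes \tau_V)\Psi[z]=\Psi[\int_V z]$ for all pure $z \in \lw(Z \oplus V)$. Write $z$ as in \eqref{eq:adapted}. A shear changes neither side, so we may assume that all $u_j$ vanish. The left side is then $\Psi[z']$ times the scalar $\tau_V\Psi[v_1 \wedge \cdots \wedge v_t]$. Choose $g \in \GL(V)$ with $ge_j=v_j$ for $j \le t$. The scalar is $\chi(\det g) \cdot b^{\dim V-t}$, which is $\chi(\det g)$ if $t=\dim V$ and zero otherwise. This proves the claim.

Now define $\Phi(X_V)=H(V)$, and for pure $x \in \lw(U \oplus V)$ put
\begin{equation} \label{eq:Phi}
\Phi[x]=(\beta_U \otimes 1) \circ (1 \otimes \Psi[x]) \colon H(U) \to H(V).
\end{equation}
With $d$ as in \eqref{eq:comp}, the claim gives
\[
(1 \otimes \beta_V \otimes 1)(\Psi[x] \otimes \Psi[y])=(1 \otimes \tau_V \otimes 1)\Psi[d(x \wedge y)]=\Psi[y \circ x].
\]
This says that $\Phi[y] \circ \Phi[x]=\Phi[y \circ x]$. Lemma~\ref{lem:univ-2} gives $\Phi(\gamma(f))=H(f)$, so $\Phi$ preserves identities and the symmetry. It clearly preserves tensor products and the orientation, and it extends to $\cJ$.

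Finally, for $H=X$ we have $\Psi[x]=[x]$, and $\beta_U$ is the evaluation map of \S \ref{ss:tensor}. Thus \eqref{eq:Phi} expresses every morphism of $\cJ^0$ in terms of $\gamma$, $\iota$, and $\tau$. This proves uniqueness.
\end{proof}

\begin{remark} \label{rmk:compress}
The group algebra $\bC[\bF]$ is an oriented $\bF$-Hopf algebra in $\Vect$ with trivial character. Thus $X \otimes \bC[\bF]$ is an oriented $\bF$-Hopf algebra in $\cJ$ with $a=b=0$ and character $\chi$. The theorem gives a tensor functor $\cJ \to \cJ$ taking $X$ to $X^{\oplus q}$. This functor is not full, so $\cJ$ is not incompressible in the sense of \cite{CEO}.
\end{remark}

\section{Comparison with oligomorphic categories} \label{s:compare}

In this section, we relate $\cJ$ to three discrete categories.

\subsection{Knop's category} \label{ss:knop}

For $R \subset U \oplus V$ and $S \subset V \oplus W$, let $i$ be the dimension of $(R \cap V) \cap (S \cap V)$ and let $j$ be the codimension of $\pr_V(R)+\pr_V(S)$ in $V$. In Knop's category $\uRep(\GL_t(\bF))$, the composite of $[R]$ and $[S]$ is $t^i[S \circ R]$ \cite{Knop}. In general $\deg(S \circ R)=\deg R+\deg S+j-i$. Thus, if we rescale each $[R]$ by $b^{-\deg R}$ and put $a=t/b$, the composition law becomes
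\[
[S] \circ [R]=a^ib^j [S \circ R].
\]
This formula makes sense for all $(a,b) \in \bC^2$. For $b \ne 0$ it gives $\uRep(\GL_{ab}(\bF))$, and at the origin it gives $\cJ(\bF,1)$.

Consider the line $a=0$. Every member with $b \ne 0$ is equivalent to $\uRep(\GL_0(\bF))$, which is semi-simple \cite{Knop} and generated by an \'etale algebra. The member at $b=0$ is also semi-simple, but has no non-trivial \'etale algebra. Discreteness is therefore not a closed condition in families of semi-simple categories.

\subsection{The Cantor set}

Snowden \cite{Snowden1} constructs a semi-simple pre-Tannakian category $\bC[\Vect_{\bF}]^{\sharp}_{\chi}$. It is the additive--Karoubian envelope of the category with objects $[M]$, for $M$ a finite dimensional $\bF$-vector space, whose morphisms are combinations of symbols $[f]$, for $f$ a linear map, subject to $[cf]=\chi(c)[f]$. Its tensor product is induced by $\otimes_{\bF}$. For $\bF=\bF_2$, it is the category attached to the oligomorphic group of homeomorphisms of the Cantor set, with one of its two measures \cite{Snowden2}.

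\begin{proposition} \label{prop:cantor}
If $p=2$, there is a tensor functor $\cJ(\bF,\chi) \to \bC[\Vect_{\bF}]^{\sharp}_{\chi}$ taking $X_V$ to $[\lw V]$.
\end{proposition}

\begin{proof}
Formula \eqref{eq:comp} is bilinear, and so defines $y \circ x$ for arbitrary elements $x$ and $y$. Since $p=2$, the identities in \S \ref{s:constr} hold with no signs. Thus $x \in \lw(U \oplus V)$ defines a linear map $T_x \colon \lw U \to \lw V$ by $T_x(z)=x \circ z$. This assignment is linear in $x$, and compatible with composition, identities, tensor products, and the symmetry. The functor is given by $[x] \mapsto [T_x]$.
\end{proof}

By Tannakian reconstruction \cite[\S 8]{Deligne1}, $\cJ(\bF_2,1)$ is therefore a category of representations of an affine group scheme in an oligomorphic tensor category.

\subsection{The Delannoy category}

Suppose that $B$ is an object of a pre-Tannakian category, equipped with morphisms $v_{i,j} \colon B^{\otimes i} \to B^{\otimes j}$ that are invariant under permutations of the inputs and of the outputs. A finite directed graph $\Gamma$ then determines a scalar $Z(\Gamma)$: place $v_{i,j}$ at each vertex with $i$ incoming and $j$ outgoing edges, and contract along the edges. Graphs with external legs similarly determine morphisms, which we call \defn{networks}.

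In $\cJ$, let $B$ be the image of $\theta$. Let $v_{i,j}$ be induced by applying $\gamma$ to the $j \times i$ matrix with all entries~$1$. We write $Z_{\bF,\chi}$ for the resulting function on graphs.

Now let $\cD$ be the Delannoy category over $\bC$ \cite{HSS}. It is generated by an object $\cC(\bR)=\bbone \oplus L_{\bullet} \oplus L_{\circ}$, where $L_{\bullet}$ and $L_{\circ}$ are dual simple objects of dimension $-1$. Morphisms between tensor powers of $\cC(\bR)$ are functions on powers of $\bR$ that depend only on the relative order of the coordinates. They are composed by integrating with respect to the compactly supported Euler characteristic, denoted $\vol$.

Let $S \in \End(\cC(\bR))$ be the indicator function of $x<y$. Then $-S$ is a non-zero idempotent of trace zero. Its image $B$ is thus $\bbone \oplus L_{\bullet}$ or $\bbone \oplus L_{\circ}$, and so $B$ and its dual generate $\cD$. Let $v_{i,j}$ be induced by $(-1)^{j+1}$ times the indicator function of the small diagonal in $\bR^{i+j}$, with $v_{0,0}=1$. We write $Z_{\cD}$ for the resulting function on graphs.

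\begin{proposition} \label{prop:delannoy}
We have the following:
\begin{enumerate}[(a)]
\item In $\cD$, networks span all morphisms between tensor powers of $B$.
\item If $\chi \ne 1$ and $\Gamma$ has $e$ edges, then $|Z_{\bF,\chi}(\Gamma)-Z_{\cD}(\Gamma)| \le e/(q-1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) These morphisms are spanned by those induced from indicator functions of weak orderings of the coordinates. Given a weak ordering, form a network with one vertex for each block of equal coordinates. Attach the external legs to their blocks, and join consecutive blocks by an edge. With the edges directed appropriately, this network gives the required morphism up to sign.

(b) Let $n$ be the number of vertices of $\Gamma$. The signs attached to the edges cancel, and so $Z_{\cD}(\Gamma)=(-1)^n \vol(\Omega)$, where $\Omega \subset \bR^n$ is defined by one strict inequality for each edge. The set $\Omega$ is open and convex, and it is non-empty exactly when $\Gamma$ has no directed cycle. Thus $Z_{\cD}(\Gamma)$ is $1$ if $\Gamma$ has no directed cycle, and $0$ otherwise.

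Let $M$ be the $e \times e$ matrix whose $(\ell',\ell)$ entry is $1$ if the edge $\ell$ ends where $\ell'$ begins, and $0$ otherwise. By \eqref{eq:trace}, $Z_{\bF,\chi}(\Gamma)$ is the average of $\chi(P(c))$ over $c \in (\bF^{\times})^e$, where
\[
P(c)=\det(1-M \cdot \operatorname{diag}(c)).
\]
If $\Gamma$ has no directed cycle, then $P=1$ and we are done. Otherwise, the product of the variables along a simple directed cycle has coefficient $\pm 1$ in $P$. The polynomial $P$ has degree at most one in each variable. So for an edge $\ell$ of this cycle we have $P=P_0+P_1c_{\ell}$, where $P_0$ and $P_1$ do not involve $c_{\ell}$, and $P_1$ is a non-zero polynomial of degree less than $e$.

The proportion of points at which $P_1$ vanishes is at most $(e-1)/(q-1)$. At any other point, the sum of $\chi(P)$ over $c_{\ell} \in \bF^{\times}$ is $-\chi(P_0)$, since $\chi \ne 1$. Hence $|Z_{\bF,\chi}(\Gamma)| \le e/(q-1)$.
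\end{proof}

The trace pairings in $\cD$ are perfect. So (a) shows that $\cD$ is determined by $Z_{\cD}$: it is the additive--Karoubian envelope of the category of networks, modulo those combinations whose closures all vanish. Part (b) shows that $Z_{\cD}$ is the limit of $Z_{\bF,\chi}$ as $q \to \infty$. In this sense, the Jacobi categories with $\chi \ne 1$ are $q$-analogs of the Delannoy category.

\end{document}
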